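# The double pendulum is non-integrable and chaotic for all masses and lengths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a planar double pendulum has a second meromorphic first integral only in the two trivial cases: the links are uncoupled, or the potential is constant. For the classical pendulum with two point masses we prove more. For all masses and lengths, every sufficiently high energy level carries a transversal homoclinic orbit, and hence has positive topological entropy. The proofs are not computer-assisted.

## 1. Introduction

A planar double pendulum has configuration $(\theta_1,\theta_2)\in\mathbb T^2$ and energy $H=T+V$, where
$$
T=\tfrac12\big(a\dot\theta_1^2+2c\cos(\theta_2-\theta_1)\,\dot\theta_1\dot\theta_2+b\dot\theta_2^2\big),\qquad V=-\operatorname{Re}\big(g_1e^{i\theta_1}+g_2e^{i\theta_2}\big).
$$
Here $a,b>0$, $c\ge0$, $ab>c^2$ and $g_1,g_2\in\mathbb C$. This covers two hinged rigid bodies with arbitrary mass distributions. The *classical* double pendulum has point masses $m_1,m_2$ on rods of lengths $l_1,l_2$, so that
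$$
a=(m_1+m_2)l_1^2,\qquad b=m_2l_2^2,\qquad c=m_2l_1l_2,\qquad (g_1,g_2)=(g/l_1)\,(a,c).
$$
If $c=0$ the links decouple, and if $g_1=g_2=0$ the angular momentum is conserved. **We exclude these two integrable cases from now on.**

### Previous results

Non-integrability has been established in limiting regimes or for restricted parameters.

- Burov [5] and Moauro–Negrini [10] used splitting of separatrices at high energy, under restrictions on the parameters.
- Dullin [6] treated nearly uncoupled pendulums.
- Bolotin–Negrini [4] gave a variational proof for a range of parameters, at energies near $\max V$.
- Ivanov [8] treated three parameter sets numerically, and limiting regimes with small mass ratio analytically.
- Salnikov [15], addressing a question of Ramis, computed non-commuting monodromy matrices numerically for equal masses and lengths.

To my knowledge, no previous result covers all masses and lengths. Szumiński and Kapitaniak [16] describe a non-integrability proof for the classical double pendulum as "still missing". The obstacle they name is that Morales–Ramis theory needs an explicit particular solution, and none is known.

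### New results

Let $\Sigma_h=\{H=h\}$ and $h_*=\max V=|g_1|+|g_2|$. We call a function on a connected real-analytic manifold *meromorphic* if it is a quotient of two real-analytic functions. A meromorphic function on the complexified phase space $(\mathbb C/2\pi\mathbb Z)^2\times\mathbb C^2$ is a quotient of holomorphic functions. Its real and imaginary parts on the real phase space are therefore meromorphic in this sense.

**Theorem A.** *For every double pendulum and all but countably many $h>h_*$, the flow on $\Sigma_h$ has no non-constant meromorphic first integral. Consequently there is no meromorphic first integral independent of $H$ on any region $\{h_1<H<h_2\}$ with $h_*\le h_1<h_2$, nor on the real or complexified phase space.*

**Theorem B.** *For every classical double pendulum there is $h_0$ such that, for all $h>h_0$, the flow on $\Sigma_h$ has a hyperbolic periodic orbit with a transversal homoclinic orbit.*

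By [13, Ch. III], each level in Theorem B contains a horseshoe, has positive topological entropy, and carries no non-constant analytic integral. We make no claim about individual levels $h\le h_*$.

### Method

We adapt the strategy that Orieux, Caillau, Combot and Féjoz [14] used for the minimum-time Kepler problem, which rests on the theories of Ziglin [18] and Morales–Ramis [12]. One finds an invariant submanifold on which the motion is explicit and takes a position coordinate as time. The obstruction then comes from the monodromy of the variational equation on the resulting Riemann surface.

We supply the missing submanifold by adjoining the level $h=\infty$. Treating a small parameter as a phase variable in this way goes back to Morales-Ruiz [11]; see also Yagasaki [17].

Section 3 gives the monodromy obstruction. Section 4 transfers it to real, finite energies. Section 5 proves Theorem B and is independent of Sections 3 and 4.

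## 2. The variational equation at infinite energy

Put $\theta=\theta_1$, $\varphi=\theta_2-\theta_1$, $v=\dot\varphi$, and
$$
A=a+c\cos\varphi,\quad B=b+c\cos\varphi,\quad I=A+B,\quad D=ab-c^2\cos^2\varphi,\quad \Delta=ab-c^2 .
$$
Then $D=bI-B^2=aI-A^2$. The angular momentum $J=I\dot\theta+Bv$ satisfies $2TI=J^2+Dv^2$. With $f(\varphi)=g_1+g_2e^{i\varphi}$ we have $V=-\operatorname{Re}(e^{i\theta}f)$.

Rescaling time turns the flow on $\Sigma_h$ into that of $T+\varepsilon V$ at energy $1/2$, where $\varepsilon=1/(2h)$. Along this flow,
$$
\dot J=\varepsilon\operatorname{Re}(ie^{i\theta}f).\tag{1}
$$
We use $(\theta,\varphi,v)$ as coordinates where $J>0$. On the invariant submanifold $\varepsilon=0$, the momentum $J$ is a constant $j$, and
$$
Dv^2=I-j^2,\qquad \dot\theta=(j-Bv)/I .\tag{2}
$$
The reduced flow in $(\varphi,v)$ has a hyperbolic saddle $O=(\pi,0)$, which is a nondegenerate critical point of $j$. It lies on the level $j=j_*:=\sqrt{a+b-2c}$. This level $\Gamma$ consists of $O$ and two homoclinic loops.

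Write the first variation of $J$ in $\varepsilon$ as $\operatorname{Re}(ie^{i\theta}Y)$. Then (1) leads to the variational equation
$$
\dot Y+i\dot\theta\,Y=f .\tag{3}
$$

**Lemma 1.** *Equation (3) has an analytic solution $Y_*(\varphi,v)$ near $O$.*

*Proof.* Choose Morse coordinates with $j-j_*=\xi\eta$. The reduced vector field is a nonvanishing multiple of $L=\xi\partial_\xi-\eta\partial_\eta$. So (3) reads $LY+iRY=G$, with $R(0)$ real and nonzero.

Write $R=R_0(\xi\eta)+LS$ with $S$ analytic. Split the Taylor series of $e^{iS}G$ as $\sum_{k\in\mathbb Z}G_k$ with $LG_k=kG_k$. Then
$$
Y_*=e^{-iS}\sum_k \frac{G_k}{k+iR_0}
$$
is a solution. The series converges because $|k+iR_0|\ge|R(0)|/2$ on a small polydisc. ∎

Let $v_\pm=\pm\sqrt{(I-j^2)/D}$ and $\vartheta_\pm(\varphi)=\int_0^\varphi (j/v_\pm-B)\,I^{-1}d\varphi$. With $\varphi$ as time, (3) becomes
$$
d\big(e^{i\vartheta_\pm}Y\big)=e^{i\vartheta_\pm}f\,d\varphi/v_\pm .\tag{4}
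$$
For small $\delta>0$, define
$$
M_\pm(j)=\int_{-\pi+\delta}^{\pi-\delta}e^{i\vartheta_\pm}f\,\frac{d\varphi}{v_\pm}-\Big[e^{i\vartheta_\pm}Y_*(\varphi,v_\pm)\Big]_{-\pi+\delta}^{\pi-\delta}.\tag{5}
$$
These functions are analytic near $j_*$, and by (4) their germs do not depend on $\delta$. They measure the failure of $Y_*$ to return to itself along the two loops.

**Lemma 2** (Poincaré–Melnikov criterion). *If $M_+(j_*)\ne0$ or $M_-(j_*)\neq0$, then for all small $\varepsilon>0$ the periodic orbit continuing $O$ has a transversal homoclinic orbit.*

*Proof.* Near the periodic orbit, the time derivative of $J-\varepsilon\operatorname{Re}(ie^{i\theta}Y_*)$ is $O(\varepsilon^2)$ in $C^1$. Orbits on the local stable and unstable manifolds approach the periodic orbit exponentially. Hence on both manifolds this function equals one and the same constant, up to $O(\varepsilon^2)$.

Now integrate (1) along the loop $\pm$ up to the section $\varphi=0$. There the two manifolds are graphs $J^u(\theta)$ and $J^s(\theta)$, smooth in $(\theta,\varepsilon)$, and
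$$
J^u-J^s=\pm\varepsilon\operatorname{Re}\big(ie^{i\theta}M_\pm(j_*)\big)+O(\varepsilon^2).
$$
The leading term has simple zeros, so the implicit function theorem applies. ∎

## 3. The monodromy obstruction

**Proposition 3.** *For every double pendulum, $M_+$ and $M_-$ are not both identically zero.*

*Proof.* Suppose they are. Then $Y_*$ extends to an analytic solution of (3) near $\Gamma$. We show that the existence of such a solution forces $cg_2=bg_1$.

**Step 1: matching at a turning point.** For real $j$ slightly below $j_*$, the functions $Y_\pm(\varphi)=Y_*(\varphi,v_\pm(\varphi))$ are $2\pi$-periodic solutions of (4). The equation $I(\zeta)=j^2$ has a root $\zeta=\pi+iy$ with $y>0$ small, and $v_\pm$ vanish there. Since $Y_*$ is holomorphic near $O$,
$$
Y_+(\zeta)=Y_-(\zeta).\tag{6}
$$

**Step 2: moving the turning point.** Define $0<\eta_0\le\eta_1$ by $c\cosh\eta_0=\sqrt{ab}$ and $2c\cosh\eta_1=a+b$. The domain
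$$
\mathcal D=\{\operatorname{Im}\varphi>0\}\setminus\{\eta_0\le\operatorname{Im}\varphi\le\eta_1,\ \operatorname{Re}\varphi\notin(0,\pi)\}
$$
is simply connected and contains no zero of $ID$. Take $\zeta\in\mathcal D$ as the parameter, with $j=\sqrt{I(\zeta)}$. For real $\varphi$ we have $I(\varphi)\ne I(\zeta)$. So the equations for $Y_\pm$ have coefficients that are $2\pi$-periodic in $\varphi$ and holomorphic in $\zeta$.

Their multipliers $e^{-i\vartheta_\pm(2\pi)}$ are non-constant, because $\vartheta_\pm(2\pi)\to\pm\infty$ as $j\uparrow j_*$. Outside a discrete set of $\zeta$, the periodic solutions $Y_\pm$ are therefore unique and holomorphic in $\zeta$.

Continue them in $\varphi$ to $\mathcal D\cap\{\operatorname{Im}\varphi<\operatorname{Im}\zeta\}$, which is simply connected and free of singularities. At $\varphi=\zeta$ the equations are regular in the variable $\sqrt{\varphi-\zeta}$. Hence the limits $Y_\pm(\zeta)$ exist and are holomorphic in $\zeta$. By the identity theorem, (6) holds for all $\zeta$ outside the discrete set.

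**Step 3: monodromy.** Let $\operatorname{Im}\zeta>\eta_1$. Replacing $\zeta$ by $\zeta+4\pi$ changes neither $j$ nor $v_\pm$, so it does not change $Y_\pm$. Thus
$$
Y_+(\zeta+4\pi k)=Y_-(\zeta+4\pi k)\qquad(k\in\mathbb Z).\tag{7}
$$
Put $z=e^{i\varphi}$. In the disc $|z|<e^{-\eta_1}$, the function $(I-j^2)/D$ is holomorphic and has exactly two zeros, $0$ and $e^{i\zeta}$, both simple. So $v_\pm$ are $2\pi$-periodic in the strip $\eta_1<\operatorname{Im}\varphi<\operatorname{Im}\zeta$.

Since $B/I=1/2$ at $z=0$, the multipliers of (4) in this strip are $-e^{\mp i\Omega}$, where
$$
\Omega=\oint\frac{j\,d\varphi}{v_+I}=\oint\frac{\sqrt{-D}}{I}\Big(1-\frac I{j^2}\Big)^{-1/2}d\varphi
$$
and $\oint$ is taken over a horizontal period. We have
$$
\pm\sqrt{-D}=c\cos\varphi-\frac{ab}{2c\cos\varphi}+O(z^3).
$$
For large $j$, the coefficient of $j^{-4}$ in $\Omega$ is therefore $\frac38\oint I\sqrt{-D}\,d\varphi=\mp\frac{3\pi}4\Delta\ne0$. So $\Omega$ is non-constant, and we can fix $\zeta$ such that (7) holds and $e^{2i\Omega}\ne1$.

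In the strip, write $Y_\pm$ as a periodic solution $Y^0_\pm$ plus a solution of the homogeneous equation. Then (7) reads
$$
Y_+^0(\zeta)-Y_-^0(\zeta)+C_+e^{-2ik\Omega}+C_-e^{2ik\Omega}=0\qquad(k\in\mathbb Z)
$$
for some constants $C_\pm$. It follows that $Y^0_+(\zeta)=Y^0_-(\zeta)$.

Consider the Riemann surface $v^2=(I-j^2)/D$ over the disc. Over $|z|=|e^{i\zeta}|$ lie two circles, which meet at the branch point $z=e^{i\zeta}$. The equation is regular at that point, so $Y_+^0$ and $Y_-^0$ define the same germ of solution there. This germ returns to itself along each circle.

Together the two circles bound the part of the surface over $|z|<|e^{i\zeta}|$. That part is a disc, and its only singular point is $z=0$. So (3) has a solution $Y$ that is single-valued on a punctured neighbourhood of the point $z=0$ of the surface.

**Step 4: a residue.** Use the local coordinate $s=\sqrt z$, and put $z_k=e^{i\theta_k}$. By (2),
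$$
v^2=-\frac{4z}{c}(1+O(z)),\qquad \dot\theta_1=-\frac v2(1+O(s)),\qquad \dot\theta_2=\frac v2(1+O(s)).
$$
Hence $z_1$ has a simple pole and $z_2=zz_1$ has a simple zero. The form $z_2\,dt=z_2\,d\varphi/v$ has a simple pole, with some residue $r\ne0$.

The momentum $p_1=a\dot\theta_1+c\cos\varphi\,\dot\theta_2$ satisfies $\dot p_1=c\sin\varphi\,\dot\theta_1\dot\theta_2$. Together with $2T=1$, this gives
$$
z_1=-i\frac{d}{dt}(z_1p_1)+cz_2\dot\theta_1\dot\theta_2+bz_1\dot\theta_2^2 .
$$
The last two terms add up to $-(b/c)z_2(1+O(s))$. So $z_1\,dt$ has residue $-br/c$.

On the other hand, $(g_1z_1+g_2z_2)\,dt=d(z_1Y)$ has residue zero. Therefore $cg_2=bg_1$.

The existence of a solution near $\Gamma$ is preserved when the two links are exchanged, with $e^{-i\varphi}Y$ in place of $Y$. So also $cg_1=ag_2$. Since $ab\ne c^2$, we get $g_1=g_2=0$, a contradiction. ∎

## 4. Proof of Theorem A

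By Maupertuis' principle, the orbits on $\Sigma_h$ for $h>h_*$ are the geodesics of the analytic metric $(1-2\varepsilon V)\,2T$ on $\mathbb T^2$. This metric is defined for all $\varepsilon$ in the interval $\mathcal I=(-1/(2h_*),\,1/(2h_*))$.

For primitive $k\in\mathbb Z^2$, let $\ell_{k,\varepsilon}(q)$ be the distance from $q$ to $q+2\pi k$ in the universal cover, with coordinates $(\theta,\varphi)$. Its minimum points are the points on the shortest closed geodesics of class $k$.

We use two classical facts [7], [2, §6]. Shortest closed geodesics of a primitive class on $\mathbb T^2$ are simple and pairwise disjoint. Their lifts minimize length between any two of their points.

Consequently, if $q$ is a minimum point, then $q+2\pi k$ is not in the cut locus of $q$. The implicit function theorem then gives:
$$
\ell_{k,\varepsilon}(q)\text{ is analytic in }(\varepsilon,q)\text{ near every }(\varepsilon_0,q_0)\text{ such that }q_0\text{ minimizes }\ell_{k,\varepsilon_0}.\tag{8}
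$$

Let $\mathcal P_k$ be the set of $\varepsilon\in\mathcal I$ for which $\ell_{k,\varepsilon}$ is constant. By Proposition 3, fix a sign with $M_\pm\not\equiv0$, and put $k_n=(n,\pm1)$.

**Lemma 4.** *For all large $n$, the set $\mathcal P_{k_n}$ is discrete in $\mathcal I$.*

*Proof.* We first show that each $\mathcal P_k$ is discrete or equal to $\mathcal I$. This dichotomy is modelled on [1]. The set $\mathcal P_k$ is closed. If $\varepsilon_0$ is an accumulation point, then by (8) the function $\ell$ is analytic near $\{\varepsilon_0\}\times\mathbb T^2$. By the identity theorem, $\mathcal P_k$ contains a neighbourhood of $\varepsilon_0$. So the set of accumulation points is open and closed in $\mathcal I$.

Now let $\varepsilon=0$ and $0<j<j_*$. During one period of $\varphi$ on the branch $v_\pm$, the angle $\theta$ advances by $\int_0^{2\pi}(j/|v_\pm|\mp B)I^{-1}d\varphi$. This increases to $+\infty$ as $j\uparrow j_*$. For large $n$ it equals $2\pi n$ at some $j_n$, and $j_n\to j_*$. Hence $M_\pm(j_n)\neq0$ for large $n$.

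The corresponding orbits foliate $\mathbb T^2$ by closed geodesics of class $k_n$. They are shortest, because their momentum $j_n\,d\theta+p_\varphi(\varphi)\,d\varphi$ is a closed 1-form of norm one that calibrates them. By the first variation formula and (4)–(5), at $q=(\theta_0,0)$ we get
$$
\partial_\varepsilon\ell_{k_n,\varepsilon}(q)\big|_{\varepsilon=0}=-\oint V\,dt=\pm\operatorname{Re}\big(e^{i\theta_0}M_\pm(j_n)\big).
$$
This depends on $\theta_0$, so $\mathcal P_{k_n}\ne\mathcal I$. ∎

**Lemma 5.** *Let $X$ be a nonvanishing analytic vector field on a compact connected analytic 3-manifold. Let $C_1,C_2,\dots$ be closed orbits whose homology classes are pairwise distinct up to sign. Then an analytic function $G$ that vanishes on all $C_n$ is zero.*

*Proof.* Suppose $G\not\equiv0$, and let $Z=\{X^mG=0\text{ for all }m\ge0\}$. This compact set is invariant and contains every $C_n$. It is an analytic set of dimension at most 2, since the functions $X^mG$ extend to a common complex neighbourhood.

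Let $Z_2$ be the set of points near which $Z$ is an analytic surface. Both $Z_2$ and $Z\setminus Z_2$ are invariant and semianalytic, and $Z\setminus Z_2$ is compact of dimension at most 1 [3]. By the triangulation theorem [9], $Z\setminus Z_2$ is a finite graph and $Z_2$ is a surface of finite topological type.

A finite graph contains only finitely many disjoint circles. On a surface of finite type, disjoint simple closed curves fall into finitely many isotopy classes. So the $C_n$ represent only finitely many homology classes, a contradiction. ∎

*Proof of Theorem A.* Fix $n_0\ge1$ such that Lemma 4 applies for $n\ge n_0$. Let $\varepsilon=1/(2h)$ lie outside the countable set $\bigcup_{n\ge n_0}\mathcal P_{k_n}$. For each $n\geq n_0$, let $C_n\subset\Sigma_h$ be the orbit of a shortest closed geodesic of class $k_n$.

Suppose $F=P/Q$ is a non-constant meromorphic integral on $\Sigma_h$. Apply Lemma 5 to $G=Q\,|Q\,dP-P\,dQ|^2$, using any analytic metric on $\Sigma_h\cong\mathbb T^3$. We obtain a point of some $C_n$ at which $F$ is analytic and $dF\ne0$.

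The return map to a small transversal at this point preserves $F$ and an area form. It therefore commutes with the Hamiltonian flow of $F$ on the transversal, and so has an arc of fixed points.

This arc gives a smooth family of distinct closed geodesics of class $k_n$. They all have the same length, so they are shortest and hence disjoint. They therefore sweep out a set with nonempty interior.

So the minimum set of $\ell_{k_n,\varepsilon}$ has nonempty interior. By (8) and the identity theorem, that interior is also closed. Thus $\ell_{k_n,\varepsilon}$ is constant, contrary to the choice of $\varepsilon$.

Finally, let $F=P/Q$ be a meromorphic integral on $\{h_1<H<h_2\}$. For all but countably many $h$ in this range, $Q\not\equiv0$ on $\Sigma_h$ and $F$ is constant there. By continuity, $(Q\,dP-P\,dQ)\wedge dH\equiv0$. ∎

## 5. Proof of Theorem B

After rescaling $T$ and $V$, we may assume $c=1$ and $f=a+e^{i\varphi}$. From now on $j=j_*=\sqrt{a+b-2}$ and $M_\pm=M_\pm(j_*)$. By Lemma 2, it suffices to prove the following.

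**Proposition 6.** *If $\min(a,b)\le5$, then $M_+-M_->0$. If $a,b\ge5$, then $M_+>0$.*

Put $x=\cos\varphi$, $u=\sin\frac\varphi2$, $p=\cos\frac\varphi2$ and $\tau=\operatorname{artanh}u$, so that $d\tau=d\varphi/(2p)$. Primes denote $d/d\varphi$. On the loops, $v_\pm=\pm2p/\sqrt D$ and $\vartheta_\pm=\pm\Theta-\gamma$, where
$$
\Theta=\int_0^\tau n\,d\tau,\qquad n=\frac{j\sqrt D}{I},\qquad \gamma=\int_0^\varphi\frac BI\,d\varphi=\frac\varphi2-\beta .
$$
Here $\beta'=(a-b)/(2I)$. Explicitly,
$$
\beta=\kappa\arctan\Big(\rho\tan\frac\varphi2\Big),\qquad \kappa=\frac{a-b}{\sqrt{(a-b)^2+4\Delta}},\qquad \rho^2=\frac{a+b-2}{a+b+2}.
$$
In particular $0<\gamma<\varphi$ on $(0,\pi)$.

In (5), substitute $d\varphi/v_\pm=\pm I\,d\Theta/j$, integrate by parts, and let $\delta\to0$. The boundary terms cancel, because (3) gives $Y_*(O)=-ijf(\pi)$. We obtain
$$
jM_\pm=i\int_{-\pi}^{\pi}e^{\pm i\Theta}\,d\big(Ie^{-i\gamma}f\big).\tag{9}
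$$

### 5.1 The case $\min(a,b)\le5$

Let
$$
w=\operatorname{Re}(e^{-i\gamma}f)=A\cos\gamma+\sin\varphi\sin\gamma=(a+1)p\cos\beta+(a-1)u\sin\beta,
$$
and let $U=Iw-(Iw)|_{\varphi=\pi}$. By (9) and parity,
$$
\frac j4(M_+-M_-)=-\int_0^\pi\sin\Theta\;U'\,d\varphi=\int_0^\infty U\cos\Theta\,d\Theta .\tag{10}
$$
Differentiating $w$ gives $-Iw'=\Delta\sin\gamma+w\sin\varphi$. So $w$ decreases on $(0,\pi)$ wherever $w\ge0$, and
$$
-U'=uE,\qquad E:=\Delta\frac{\sin\gamma}{u}+6pw .
$$

**Lemma 7.** *There is $\alpha\in(0,1]$ such that $n\le\sqrt5\,\alpha$, and $E(\varphi_1)\ge\alpha E(\varphi_2)>0$ whenever $0<\varphi_1\le\varphi_2<\pi$.*

*Proof.* We have $n^2\le D/I\le\min(a,b)\le5$. So $\alpha=1$ works whenever $E$ is positive and non-increasing.

*Case $a\ge b$.* Here $a>1$, $b\le5$, $\gamma$ is concave, and $0<\gamma\le\varphi/2$. Hence $w\ge A\cos\gamma>0$, so $E>0$ and $(6pw)'\le-3uA\cos\gamma$.

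If $B\le0$, then $\gamma'\le 0$, so $(\sin\gamma/u)'\le0$ and $E'\le0$. If $B>0$, then $\sin\gamma\ge\gamma\cos\gamma\ge2u\gamma'\cos\gamma$, so
$$
\Big(\frac{\sin\gamma}u\Big)'\le\frac{1-p}{u}\,\gamma'\cos\gamma\le\frac{uB}{I}\cos\gamma .
$$
Using $\Delta\le D=AB-xI$ and $B\le A$, we get
$$
\frac{\Delta B}{AI}\le\frac{B^2}I-\frac{xB}A\le\frac B2+\max(-x,0)=\frac{b+|x|}2\le3 .
$$
Thus $E'\le0$ again.

*Case $a\le b$.* Here $\beta\le0$. Both $\cos\beta$ and $R=\sin|\beta|/\tan\frac\varphi2$ are non-increasing, the latter because $\sin|\beta|$ is concave in $\tan\frac\varphi2$. We have
$$
E=\Delta(\cos\beta+R)+6pw=\big[\Delta+6(a+1)p^2\big]\cos\beta+\big[\Delta-6(a-1)u^2\big]R .
$$
If $a\le1$, then $w\ge0$, and the first expression is positive and non-increasing. If $a>1$ and $N:=6(a-1)-\Delta\le0$, the same holds for the second expression.

It remains to treat $a>1$ and $N>0$. Then $E=E_0-Npu\sin|\beta|$, where
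$$
E_0=\big[\Delta+6(a+1)p^2\big]\cos\beta+\Delta p^2R\ \ge\ 2p\sqrt{12\Delta}\,\cos\beta
$$
and $E_0$ is non-increasing.

Put $d=b-a$ and $r=(a-1)(5-a)$, so that $r\le\frac45a^2$. Then $N=r-ad$ and $\Delta=a^2-1+ad$. Hence $\kappa^2\le d/(4a)<1/5$, which gives $\tan|\beta|\le2|\kappa|\le d/\sqrt\Delta$. Also
$$
\frac{Nd}\Delta\le\frac{r^2}{4a\cdot2(a-1)}\le\frac{a(5-a)}{10}\le\frac58 .
$$
Therefore $Npu\sin|\beta|/E_0\le5/(16\sqrt{12})<0.1$, and so $0.9E_0\le E\le E_0$.

Finally, $\Delta<6(a-1)\le3j^2$ gives $D\le\Delta+I-j^2\le3I$, so $n^2\le3$. Thus $\alpha=0.9$ works. ∎

By Lemma 7, $0<U\le2pE/\alpha$. Since $dU/d\tau=-2puE$ and $\tau\ge\Theta/\sqrt5$,
$$
-\frac{d\log U}{d\Theta}\ge\frac{\alpha\tanh\tau}{n}\ge\frac1{\sqrt5}\tanh\frac\Theta{\sqrt5}.
$$
So $U\cosh(\Theta/\sqrt5)$ is positive and non-increasing. After an integration by parts, (10) is therefore positive provided that
$$
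C(\Theta)=\int_0^\Theta\cos t\,\operatorname{sech}(t/\sqrt5)\,dt>0\qquad\text{for }0<\Theta\le\infty .
$$
The local minima of $C$ are at $3\pi/2+2\pi k$, and their values increase with $k$. So only $C(3\pi/2)$ needs checking. We have
$$
C(\infty)=\frac{\pi\sqrt5}2\operatorname{sech}\frac{\pi\sqrt5}2>0.209 .
$$
The function $2e^{-s}-\operatorname{sech}s$ is positive and decreasing for $s>0$. Hence
$$
C(\infty)-C(3\pi/2)\le\int_0^\infty 2e^{-(t+3\pi/2)/\sqrt5}\sin t\,dt=\tfrac53e^{-3\pi/(2\sqrt5)}<0.203 .
$$
This proves the first half of Proposition 6.

### 5.2 The case $a,b\ge5$

Now $M_+$ can be exponentially small, so we move the integral to a complex contour.

Let $\nu=n|_{\varphi=\pi}$, so that $\nu^2=\Delta/j^2$. Then
$$
\frac1{\nu^2-1}=\frac1{a-1}+\frac1{b-1},\qquad 3\le\nu^2\le\min(a,b),\qquad 2\nu^2-1\le\sqrt{ab}.\tag{11}
$$
Put
$$
\lambda=\tfrac12\max(\kappa,0)\in[0,\tfrac12),\qquad \Lambda=\Theta-\gamma-\lambda\varphi,\qquad K=ab+\tfrac12 .
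$$
Computing the differential in (9) gives
$$
jM_+=2\operatorname{Re}\int_0^\pi e^{i\Lambda}\chi'\,d\varphi,\qquad
\chi(\varphi)=\int_0^\varphi e^{i\lambda s}\Big(K+\tfrac{3a}2(e^{-is}-e^{is})-\tfrac32e^{2is}\Big)ds .\tag{12}
$$

Write $\varphi=\sigma+iy$ and $\hat\sigma=\min(\sigma,\pi)$. We have $e^{-\tau}=\tan\frac{\pi-\varphi}4$, and hence $\tanh\operatorname{Re}\tau=\sin\frac\sigma2/\cosh\frac y2$. Define
$$
\mathcal T=\Big\{0<\sigma<2\pi:\ \nu\operatorname{Re}\tau>\frac{\hat\sigma}2\Big\}=\Big\{0<\sigma<2\pi:\ \cosh\frac y2<\sin\frac\sigma2\,\coth\frac{\hat\sigma}{2\nu}\Big\}.
$$
This domain is bounded and simply connected. It contains $(0,\pi]$, and its closure avoids $\sigma=2\pi$. On $\mathcal T$,
$$
\cosh\frac y2<\nu,\qquad\text{and}\qquad \cosh y<\nu^2\sin^2\frac\sigma2\quad\text{if }\sigma\ge\pi .\tag{13}
$$
The first bound follows from $\nu\operatorname{artanh}(\nu^{-1}\sin s)\le s$ on $[0,\pi/2]$, which one checks by differentiating. The second follows from $\coth^2\frac\pi{2\nu}\le\frac{\nu^2+1}2$, a consequence of $\sinh^2s\ge s^2+s^4/3$ and $\nu^2\ge3$.

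Since $|x|\le\cosh y$, (11) shows that $n$ and $\gamma$ are holomorphic on the strip $\cosh\frac y2<\nu$.

**Lemma 8.** *The function $q=e^{-\Lambda/\nu}$ is holomorphic on $\mathcal T$ and maps $\mathcal O=\{\varphi\in\mathcal T:|q|<1\}$ biholomorphically onto the unit disc. Moreover:*

1. *$\Lambda$ increases from $0$ to $\infty$ on $(0,\pi)$.*
2. *Points of $\mathcal O$ with $\operatorname{Im}q<0$ have $y>0$, and points with $\operatorname{Re}q<0$ have $\sigma>\pi$.*

*Proof.* **(a) $\operatorname{Re}\Theta\le\nu\operatorname{Re}\tau$ on $\mathcal T$.** Write $\Theta-\nu\tau=\Xi(u)$. A direct computation gives
$$
\frac{d\Xi}{du}=\frac{2(n-\nu)}{1+x}=-\frac{2(j^2+4\nu^2)(x+x_0)}{I\,(j\sqrt D+\nu I)},\qquad x_0=\frac{4\nu^2j^2+4\nu^2-j^2}{j^2+4\nu^2}.
$$
The inequality $4\nu^2\le j^2+4$ implies $2\nu^2-1\le x_0\le(a+b)/2$. The function $\Xi$ is holomorphic on the ellipse $\{\sin\frac\varphi2:\cosh\frac y2<\nu\}$, where $|x|<2\nu^2-1$.

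Take $\operatorname{Im}x\ge0$, and put $\alpha_1=\arg(x_0+x)$ and $\alpha_2=-\arg(\sqrt{ab}-x)$. Since $x$ lies in the disc with diameter $[-x_0,\sqrt{ab}]$, we have $\alpha_1+\alpha_2<\pi/2$. Also
$$
0\le\arg I\le\alpha_1,\qquad -\alpha_2/2\le\arg(j\sqrt D+\nu I)\le\pi/2 .
$$
So $|\arg(-d\Xi/du)|\le\pi/2$. By conjugation, the same holds for $\operatorname{Im}x\le0$.

Finally, $\Xi$ is purely imaginary on the imaginary axis. Integrating horizontally gives $\operatorname{Re}\Xi\le0$ for $\operatorname{Re}u\ge0$, which proves (a).

**(b) $\operatorname{Re}(\gamma+\lambda\varphi)\ge\hat\sigma/2$ on $\mathcal T$.** For $\sigma\le\pi$ we need $\operatorname{Re}\beta\le\lambda\sigma$. If $\kappa\le0$, this follows from $\operatorname{Re}\beta'\le0$ and the vanishing of $\operatorname{Re}\beta$ at $\sigma=0$. If $\kappa>0$, take $\mu\in(0,1)$ with $\mu+\mu^{-1}=a+b$. Then
$$
\operatorname{Re}\beta=\frac\kappa2\Big(\sigma-\arg(1+\mu e^{i\varphi})+\arg(1+\mu e^{-i\varphi})\Big)\le\frac{\kappa\sigma}2 .
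$$
For $\sigma\ge\pi$, (13) gives $|x|<\min(a,b)$. So $|I|>|a-b|$, that is,
$$
|\gamma'-\tfrac12|<\tfrac12 .\tag{14}
$$
Hence $\operatorname{Re}(\gamma+\lambda\varphi)$ increases with $\sigma$ for $\sigma\ge\pi$, and (b) follows.

**(c) Uniformization.** We have
$$
q=\tan\frac{\pi-\varphi}4\,\exp\frac{\gamma+\lambda\varphi-\Xi(u)}\nu .
$$
This is holomorphic on $\mathcal T$ and real on the real axis. Its only zero is $\pi$, where $q'<0$. By (a) and (b), $\liminf|q|\ge1$ at $\partial\mathcal T$. So $q$ is a proper map of degree one from $\mathcal O$ to the disc, hence a biholomorphism.

**(d) Assertion 1.** Since $\Lambda(0)=0$ and $\Lambda\to\infty$ at $\pi$, we only need $\Lambda'>0$.

If $a\le b$, then $\Lambda'=(j-Bv_+)/(v_+I)$. This is positive because $j^2-B^2v_+^2=I(1-bv_+^2)$ and $v_+^2\le4/\Delta<1/b$.

If $a\ge b$, then $\gamma'$ is non-increasing on $(0,\pi)$. Also $n$ is increasing there, since $d\log n/dx=-(2ab+(a+b)x)/(DI)<0$. Hence
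$$
2\Lambda'\ge 2\Lambda'(0)=\nu\rho^2-1-\kappa(1-\rho).
$$
Now $\nu\rho^2\ge2/\sqrt3>9/8$, while
$$
\kappa(1-\rho)\le\kappa(1-\rho^2)\le\frac{4(a+b-10)}{(a+b)^2-4}\le\frac18 .
$$

**(e) Assertion 2.** The first claim holds because $q$ is univalent, real on the real axis, and $q'(\pi)<0$.

On the segment $\sigma=\pi$, $y>0$, the number $\Xi(u)$ is real, so $\arg q=-\frac\pi2+(\operatorname{Im}\gamma+\lambda y)/\nu$. By (14) and $y<2\nu$, the second term lies in $(0,3)$. Thus $\operatorname{Re}q\ge0$ wherever $\sigma=\pi$.

The preimage of the open left half-disc is connected, misses this line, and contains real points greater than $\pi$. So it lies in $\sigma>\pi$. ∎

**Lemma 9.** *On $\mathcal T\cap\{\sigma\ge\pi\}$, the function $\operatorname{Re}\chi$ is bounded below by a positive constant. On $\mathcal T\cap\{\sigma\le\pi,\ y\ge0\}$,*
$$
\operatorname{Re}\chi(\varphi)\ge0\qquad\text{and}\qquad\operatorname{Re}\chi(\bar\varphi)\ge-20\nu^2\operatorname{Re}\chi(\varphi).
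$$

*Proof.* Let $S(s)=\sin s/s$. Then $\operatorname{Re}\chi=\sigma e^{-\lambda y}G(\sigma,y)$, where
$$
G=K\,S(\lambda\sigma)+\tfrac{3a}2\Big(e^{y}S\big((1-\lambda)\sigma\big)-e^{-y}S\big((1+\lambda)\sigma\big)\Big)-\tfrac32e^{-2y}S\big((2+\lambda)\sigma\big).
$$

*The range $\sigma\ge\pi$.* We use four elementary bounds. First, $S\le0.129$ on $[\pi,\infty)$. Next, on $[0,\pi]$,
$$
s\cos^2\tfrac s2\le0.825,\qquad s\sin s\le1.82,\qquad s\sin^3s\le1.67 .
$$
The four maxima are attained near $s=7.725$, $1.307$, $2.029$ and $1.758$, respectively.

Put $\delta=\sigma-\pi$ and $t=S(\lambda\sigma)\ge S(\sigma/2)>0$. We claim that $-S((1-\lambda)\sigma)\le\delta t/\pi$. If $\lambda\sigma\ge\delta$, the left side is at most $0$. Otherwise it is at most
$$
\frac{\delta-\lambda\sigma}\pi\le\frac\delta\pi\Big(1-\frac{\lambda\sigma}\pi\Big)\le\frac{\delta t}\pi .
$$
Using (13), $\sin\frac\sigma2=\cos\frac\delta2$ and $e^{-2y}\le4\cosh^2y$, we obtain
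$$
\begin{aligned}
\frac Gt&\ge K-3a\nu^2\max\Big(\frac{0.825}\pi,\ 0.129\cdot1.82\Big)-6\cdot0.129\cdot1.67\,\nu^4\\
&\ge K-0.79\,a\nu^2-1.3\,\nu^4 .
\end{aligned}
$$
Now $K=\nu^2(a+b-2)+\frac32$. By (11) and the Cauchy–Schwarz inequality,
$$
0.21(a-1)+(b-1)\ge(1+\sqrt{0.21})^2(\nu^2-1)\ge2.12(\nu^2-1).
$$
Therefore
$$
G/t\ge\nu^2(0.82\,\nu^2-2.91)+1.5\ge0.15\qquad\text{for }\nu^2\ge3 .
$$
On $\mathcal T$, $y$ is bounded and $t$ is bounded away from zero. This proves the first assertion.

*The range $\sigma\le\pi$, $y\ge0$.* Put $t_1=S((1-\lambda)\sigma)\ge0$. Then
$$
S(\lambda\sigma)\ge t_1,\qquad S((1+\lambda)\sigma)\le t_1,\qquad S((2+\lambda)\sigma)\le t_1 .
$$
For arguments up to $2\pi$, these hold because $S$ decreases on $[0,\pi]$ and is non-positive on $[\pi,2\pi]$. If $(2+\lambda)\sigma>2\pi$, then $S((2+\lambda)\sigma)\le\sin(\lambda\pi)/(2\pi)\le S((1-\lambda)\pi)\le t_1$.

Since $K-\frac32\ge\frac32a$ and $e^y\le4\nu^2\le4a$, it follows that
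$$
G(\sigma,y)\ge\tfrac32a\,t_1e^y,\qquad G(\sigma,-y)\ge-\tfrac32t_1e^y(a+e^y)\ge-5G(\sigma,y).
$$
Together with $e^{2\lambda y}\le e^y\le4\nu^2$, this gives the second assertion. ∎

*End of the proof of Proposition 6.* For $\operatorname{Re}\omega>0$, let
$$
\varphi(\omega)=q^{-1}(e^{-\omega/\nu}),\qquad X(\omega)=\chi(\varphi(\omega)).
$$
The function $X$ is bounded, holomorphic and $2\pi i\nu$-periodic. Its derivative decays exponentially as $\operatorname{Re}\omega\to\infty$. By Lemma 8(1), $\varphi(\omega)$ inverts $\Lambda$ on the positive real axis, and $X(\delta)\to0$ as $\delta\downarrow0$.

Rotating the contour and integrating by parts gives
$$
\int_\delta^\infty e^{i\omega}\,dX(\omega)=e^{i\delta}\Big(-X(\delta)+\int_0^\infty e^{-t}X(\delta+it)\,dt\Big).
$$
Put $\varphi_t=\varphi(\delta+it)$. Then $\varphi_{2\pi\nu-t}=\overline{\varphi_t}$. By (12) and periodicity,
$$
\frac{jM_+}2\big(1-e^{-2\pi\nu}\big)=\lim_{\delta\downarrow0}\int_0^{\pi\nu}\Big(e^{-t}\operatorname{Re}\chi(\varphi_t)+e^{-(2\pi\nu-t)}\operatorname{Re}\chi(\overline{\varphi_t})\Big)dt .
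$$
By Lemma 8(2), $\operatorname{Im}\varphi_t>0$ for $0<t<\pi\nu$. There are two cases.

- If $\operatorname{Re}\varphi_t\ge\pi$, Lemma 9 bounds the integrand below by a positive constant independent of $\delta$. By Lemma 8(2), this case includes all $t\in(\pi\nu/2,\pi\nu)$.
- If $\operatorname{Re}\varphi_t<\pi$, then $t\le\pi\nu/2$. By Lemma 9 the integrand is at least $e^{-t}(1-20\nu^2e^{-\pi\nu})\operatorname{Re}\chi(\varphi_t)$. This is non-negative, since $20\nu^2e^{-\pi\nu}\le60e^{-\pi\sqrt3}<1$.

Hence $M_+>0$. This proves Proposition 6, and with it Theorem B. ∎
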